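\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\ASEP}{ASEP}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ot}{\widetilde O}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title[Open ASEP on the coexistence line]{Convergence profile and spectral gap of the open asymmetric exclusion process on the coexistence line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
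We study the asymmetric simple exclusion process on $n$ sites with open boundaries, on the line where its low and high density phases coexist. At times of order $n^2$, and from every initial configuration, we approximate its transition kernel in total variation by means of a reflected Brownian motion, which describes the position of a shock. We deduce the profile of convergence to equilibrium, the exact asymptotics of the mixing time and the absence of cut-off. This answers a question of Gantert, Nestoridi and Schmid. We also obtain the asymptotics of every low-lying eigenvalue of the generator, including the spectral gap predicted by domain wall theory and by the Bethe ansatz. The results hold on the whole coexistence line and in a window of width $1/n$ around it. The proof combines a parabolic Stein's method for the number of particles with a thermalization estimate for the rest of the configuration.
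\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Some large Markov chains have one observable that is much slower than all the others. The chain should then first \emph{thermalize}, forgetting everything except the slow observable, and afterwards approach equilibrium as that observable does. Aljovin, Jara and Xiang \cite{AJX} made this picture quantitative for the noisy voter model on the complete graph. There the slow observable is the number of particles, which they compare with a Wright--Fisher diffusion through a parabolic version of Stein's method.

In this paper we apply their scheme to the open asymmetric simple exclusion process (ASEP) at its first-order phase transition. This chain is neither mean-field nor reversible, and its number of particles is not a Markov process. We show that this number nevertheless governs the convergence to equilibrium in total variation, as well as the bottom of the spectrum.

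\subsection{The open exclusion process}
In the open ASEP, particles perform biased random walks on a segment, with at most one particle per site, and they enter and leave at both ends. The stationary state has a low density phase, a high density phase and a maximal current phase \cite{DEHP}. The first two meet along the \emph{coexistence line}. On this line a stationary configuration consists of a region of density $\rho<\frac12$ followed by one of density $1-\rho$, and the shock between them is uniformly distributed; see \cite{DEHP,WWY}.

The \emph{domain wall theory} of \cite{KSKS,DS} postulates that the shock moves as a random walk reflected at the ends of the segment, and that this motion determines the relaxation of the system. It predicts a spectral gap asymptotic to $D\pi^2/n^2$, with an explicit $D$. De Gier and Essler \cite{dGE1,dGE2} found the same gap by a non-rigorous analysis of the Bethe equations. For special parameters there is an invariant family of shock measures which evolves exactly by random walks \cite{KJS,Sch}. This identifies some eigenvalues, but does not exclude slower ones. On $\Z$, the Brownian fluctuations of the shock were proved by Ferrari and Fontes \cite{FF}.

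\subsection{Mixing properties}
Exclusion processes often exhibit cut-off. This is the case for the ASEP on a closed segment \cite{LL} and for the symmetric process on tori of every dimension \cite{Che,HKS}. For the open ASEP, Gantert, Nestoridi and Schmid \cite{GNS} proved that the mixing time has order $n$ in the low and high density phases. They asked for its order on the coexistence line, and whether there is cut-off. Elboim and Schmid \cite{ES} treated the totally asymmetric process by last passage percolation. They determined the mixing time up to constant factors: it has order $n^2$, and there is no cut-off. Theirs is the closest earlier result.

We answer the question for every asymmetry and all boundary rates on the coexistence line. We also find the constant, the profile from each initial configuration, and the low-lying spectrum. To our knowledge, these last three results are new even in the totally asymmetric case.

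\subsection{Main ideas}
We place the process between two stationary processes with Bernoulli marginals. A maximum principle shows that, after a time of order $n$, it agrees with the first one to the left of a short window and with the second one to the right. The barriers are approximate minima of height functions. We build them with the blocking measure construction of Ferrari, Kipnis and Saada \cite{FKS}, see also \cite{BS}. In the totally asymmetric case the minimum is exact \cite{Sep}, and approximate versions on $\Z$ are used in \cite{ACH}.

It follows that the number of particles is the difference of two nearly independent boundary currents, plus two reflection terms. As in \cite{AJX}, where the semigroup method of Barbour \cite{Bar} is used, we evaluate the solution of the backwards equation of the limit diffusion along this observable. The Neumann condition absorbs the reflection terms. The result is a quantitative central limit theorem (QCLT) in Kantorovich distance, with an error of about $n^{2/3}$ particles.

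Finally we show that in a time of order $n^{3/2}$ the process forgets everything but its number of particles, and that it forgets this number on scales smaller than about $n^{3/4}$. Since $\frac23<\frac34$, the Kantorovich estimate turns into an estimate in total variation. For integer-valued variables, such a use of smoothness is classical; see \cite{RR}.

\section{Notation and results}

\subsection{The open exclusion process}
Let $\Omega_n:=\{0,1\}^{\{1,\dots,n\}}$ and fix $q\in[0,1)$ and $\gamma,\delta\ge0$. Particles jump to an empty neighbouring site at rate $1$ to the right and at rate $q$ to the left. Site $1$ is filled at rate $\alpha$ and emptied at rate $\gamma$. Site $n$ is emptied at rate $\beta$ and filled at rate $\delta$. For $r\in(0,1)$ let
\[
j(r):=(1-q)r(1-r),\qquad \alpha(r):=\frac{j(r)+\gamma r}{1-r},\qquad \beta(r):=\frac{j(r)+\delta(1-r)}{r}.
\]
The function $\alpha$ is increasing and $\beta$ is decreasing. We write $\ASEP(r,r')$ for the process with $\alpha=\alpha(r)$ and $\beta=\beta(r')$. It is irreducible.

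The Bernoulli product measure $\nu_r$ is invariant for $\ASEP(r,r)$. Indeed, the bulk and the two ends contribute $(1-q)(\eta_n-\eta_1)$, $(1-q)(\eta_1-r)$ and $-(1-q)(\eta_n-r)$ to the net probability flux into $\eta$ divided by $\nu_r(\eta)$.

The coexistence line consists of the processes $\ASEP(\rho,1-\rho)$ with $\rho\in(0,\frac12)$. We fix such a $\rho$ and a number $b\in\R$, and we set
\[
\rho_-:=\rho+\frac b{2n},\qquad \rho_+:=1-\rho+\frac b{2n}.
\]
Let $(\eta(t);t\ge0)$ be the $\ASEP(\rho_-,\rho_+)$, with generator $L_n$, semigroup $P^n_t$ and invariant measure $\mu^n$. The coexistence line is the case $b=0$.

Let $X(\eta):=\sum_x\eta_x$ be the number of particles, and define
\begin{align*}
M(\eta)&:=\frac{X(\eta)-\rho n}{(1-2\rho)n},\\
m(\eta)&:=\frac1{(1-2\rho)n}\Big(\max_{0\le y\le n}\sum_{x\le y}(\eta_x-\rho)-\max_{0\le y\le n}\sum_{x\le y}(\eta_x-1+\rho)\Big)\in[0,1].
\end{align*}
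For a configuration with a single shock, both numbers approximate the fraction of the segment that has high density. For a general configuration, $m$ predicts this fraction once the shock has formed. We write $X_t:=X(\eta(t))$ and $M_t:=M(\eta(t))$.

Throughout, $n$ is large and the constants $c,C>0$ depend only on $q,\gamma,\delta,\rho,b$. We set
\[
w:=\lceil\log^2n\rceil,\quad T:=w^4,\quad R:=w^5,\quad c_0:=\tfrac18\big(j(\tfrac12)-j(\rho)\big),\quad t_0:=\lceil n/c_0\rceil,\quad t_1:=2t_0.
\]
We write $\Ot(u)$ for $O(u\log^Cn)$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All these bounds are uniform in the initial condition.

\subsection{The distances and the limit diffusion}
We denote by $\|\mu-\nu\|$ the total variation distance. The Kantorovich distance $d_K(Y,Z)$ between real random variables is the supremum of $|\E f(Y)-\E f(Z)|$ over $1$-Lipschitz $f$. It equals the minimum of $\E|Y-Z|$ over all couplings. Let
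\[
D:=\frac{(1-q)\rho(1-\rho)}{1-2\rho},\qquad v:=(1-q)b,\qquad\vartheta:=\frac v{2D}.
\]
Let $(x_t(y);t\ge0)$ be the diffusion on $[0,1]$ started from $y$, with generator $\mc A:=D\partial_x^2+v\partial_x$ and reflection at $0$ and $1$. Its invariant law $\varpi$ has density proportional to $e^{2\vartheta x}$. Its transition density with respect to $\varpi$ is the positive continuous function
\begin{equation}\label{kernel}
p_t(x,y)=\sum_{k\ge0}e^{-\lambda_kt}\phi_k(x)\phi_k(y),\qquad \lambda_0=0,\quad \lambda_k=D\pi^2k^2+\frac{v^2}{4D}\quad(k\ge1).
\end{equation}
Here $\phi_0=1$, and $\phi_k$ is a multiple of $e^{-\vartheta x}(\pi k\cos\pi kx+\vartheta\sin\pi kx)$. These functions are orthonormal in $L^2(\varpi)$ and bounded uniformly in $k$.

\subsection{Mixing times and sharp convergence}
Our main result identifies the transition kernel.

\begin{theorem}\label{main}
The law of $m$ under $\mu^n$ converges to $\varpi$, and for every $t>0$,
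\[
\lim_{n\to\infty}\max_{\sigma\in\Omega_n}\sum_{\eta\in\Omega_n}\Big|P^n_{tn^2}(\sigma,\eta)-p_t\big(m(\sigma),m(\eta)\big)\mu^n(\eta)\Big|=0.
\]
\end{theorem}

Let $\tmix^n(\varepsilon)$ be the first time $t$ at which $\max_\sigma\|P^n_t(\sigma,\cdot)-\mu^n\|\le\varepsilon$, and let
\[
\mc G(t;y):=\frac12\int|p_t(y,x)-1|\,\varpi(dx),\qquad \mc G(t):=\max_{y\in[0,1]}\mc G(t;y).
\]

\begin{theorem}[Profile]\label{profile}
For every $t>0$,
\[
\lim_{n\to\infty}\max_{\sigma\in\Omega_n}\Big|\,\|P^n_{tn^2}(\sigma,\cdot)-\mu^n\|-\mc G(t;m(\sigma))\Big|=0.
\]
The function $\mc G$ decreases continuously and strictly from $1$ to $0$, and $\tmix^n(\varepsilon)/n^2\to\mc G^{-1}(\varepsilon)$ for every $\varepsilon\in(0,1)$. In particular there is no cut-off. For $b=0$,
\[
\mc G(t)=\int_0^1\Big|\sum_{k\ge1}e^{-D\pi^2k^2t}\cos\pi kx\Big|\,dx.
\]
\end{theorem}

Let $0=\lambda^n_0,\lambda_1^n,\dots$ be the eigenvalues of $-L_n$, repeated according to algebraic multiplicity and ordered by increasing real part.

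\begin{theorem}[Spectrum]\label{spectrum}
For every fixed $k$, the eigenvalue $\lambda^n_k$ is real and simple for $n$ large, and $n^2\lambda^n_k\to\lambda_k$. In particular, on the coexistence line the spectral gap is
\[
\lambda_1^n=(1+o(1))\,\frac{(1-q)\rho(1-\rho)}{1-2\rho}\cdot\frac{\pi^2}{n^2}.
\]
\end{theorem}

\begin{remark}
By Theorem \ref{main} and the Markov property, if $m(\eta(0))\to y$, then the finite-dimensional distributions of $m(\eta(tn^2))$ converge to those of $x_t(y)$. Together with Theorem \ref{shock} below, this gives the reflected Brownian motion of the shock postulated by domain wall theory.
\end{remark}

\section{The formation of the shock}

We construct all the processes $\ASEP(r,r')$ with $r,r'\in[\rho_-,\rho_+]$ from the same Poisson clocks. The bond $x\in\{1,\dots,n-1\}$ rings at rate $1+q$. With probability $1/(1+q)$ the ring is a \emph{right ring}, which puts $(\eta_x,\eta_{x+1})$ in increasing order. Otherwise it is a \emph{left ring}, which puts the pair in decreasing order. A clock of rate $\gamma$ empties site $1$, and a clock of rate $\delta$ fills site $n$. \emph{Entrance rings} fill site $1$. They occur at rate $\alpha(\rho_+)$ and carry uniform marks in $[0,\alpha(\rho_+)]$, and $\ASEP(r,r')$ uses those with mark at most $\alpha(r)$. \emph{Exit rings} empty site $n$. They occur at rate $\beta(\rho_-)$ and are marked and used in the same way.

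The \emph{height function} of $\eta$ is
\[
H_t(x):=J_t-\sum_{y\le x}\eta_y(t),\qquad 0\le x\le n,
\]
where $J_t$ is the net number of particles that entered at the left end up to time $t$. Thus $H_t(x)-H_s(x)$ is the current through the bond $x$, the two ends being the bonds $0$ and $n$. A right ring and a left ring at $x$ replace $H(x)$ by
\begin{equation}\label{bulk}
\min\{H(x-1),H(x+1)+1\}\quad\text{and}\quad\max\{H(x-1)-1,H(x+1)\},
\end{equation}
respectively. An integer-valued function $G_t(x)$ with $G_t(x-1)-G_t(x)\in\{0,1\}$ \emph{obeys the bulk rule} if its values at $1\le x\le n-1$ evolve by \eqref{bulk}. The following properties are checked one ring at a time.

\begin{itemize}
\item[(P1)] If $r_1\le r_2$ and $r_1'\le r_2'$, the sitewise order $\ASEP(r_1,r_1')\le\ASEP(r_2,r_2')$ is preserved.
\item[(P2)] If two processes have rates $\alpha\le\alpha'$ and $\beta\le\beta'$, any inequality $H\le H'+a$ between their heights is preserved.
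\item[(P3)] Let $G$ and $H$ obey the bulk rule. If $G\le H$ holds everywhere at time $s$, and holds at $x=0,n$ during $[s,t]$, then $G_t\le H_t$.
\item[(P4)] Let $\xi\le\xi'$ have heights $H,H'$. If they have the same $\alpha$, then $H'_t(0)-H_t(0)$ is non-increasing, and it can jump only when $\xi_1\ne\xi_1'$. If they have the same $\beta$, then $H_t(n)-H'_t(n)$ is non-increasing, and it can jump only when $\xi_n\ne\xi_n'$.
\end{itemize}

The map $\eta_x\mapsto1-\eta_{n+1-x}$ preserves the model, up to exchanging $\gamma$ with $\delta$ and $b$ with $-b$. It exchanges the two ends, and we refer to it as \emph{symmetry}.

Let $\xi^-\le\xi^\circ\le\xi^+$ be copies of $\ASEP(r,r)$ with $r=\rho_-,\frac12,\rho_+$. We start them, independently of $\eta(0)$, from an invariant law of the coupled chain on ordered triples. Their marginals are the measures $\nu_r$. Denote their heights by $H^-,H^\circ,H^+$, and put
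\[
a^-_t:=H_t(0)-H^-_t(0),\qquad a^+_t:=H_t(n)-H^+_t(n).
\]

\begin{theorem}\label{shock}
W.o.p.\ the following holds for every $t\in[t_1,n^3]$. We have $\xi^-(t)\le\eta(t)\le\xi^+(t)$. There is $z_t\in\{0,\dots,n\}$ such that $H^-_t(z_t)+a^-_t=H^+_t(z_t)+a^+_t$ and
\[
H_t(x)=H^-_t(x)+a^-_t\ \text{ for }x\le z_t-R,\qquad H_t(x)=H^+_t(x)+a^+_t\ \text{ for }x\ge z_t+R.
\]
Moreover, both $M_t$ and $m(\eta(t))$ equal $1-z_t/n+O(w/\sqrt n)$.
\end{theorem}

\subsection{\emph{A priori} estimates}
In this subsection $\xi$ is one of $\xi^-,\xi^\circ,\xi^+$, with density $r$, height $H$ and left current $J$, and $\alpha=\alpha(r)$. In the time reversal of $\xi$, site $1$ is filled at rate $\gamma r/(1-r)$ and emptied at rate $\alpha(1-r)/r$. Let $\kappa^*$ be the sum of these two rates, and let $\kappa:=\alpha+\gamma$. Since $\alpha(1-r)-\gamma r=j(r)$,
\begin{equation}\label{kappa}
\kappa^*-\kappa=(1-q)(1-2r).
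\end{equation}
Put $\bar J_t:=J_t-j(r)t$ and $I_t:=\int_0^t(\xi_1(s)-r)\,ds$. Then
\begin{equation}\label{fb}
N_t:=\bar J_t+\kappa I_t\qquad\text{and}\qquad N^*_t:=-\bar J_t+\kappa^*I_t
\end{equation}
are the compensated left currents over $[0,t]$ of $\xi$ and of its reversal. Each one is the final value of a martingale with unit jumps and bounded jump rate, and each has variance $(\alpha(1-r)+\gamma r)t$. This is a forward--backward decomposition in the spirit of \cite{LZ}.

\begin{lemma}\label{apriori}
W.o.p., no clock rings more than $w$ times in a unit subinterval of $[0,n^3]$, and for all $0\le s\le t\le n^3$ and $0\le x\le y\le n$,
\begin{align}
|H_t(x)-H_t(y)-r(y-x)|&\le w\sqrt{y-x},\label{space}\\
|H_t(x)-H_s(x)-j(r)(t-s)|&\le Cw(1+t-s)^{1/2}\quad\text{if }x\in\{0,n\},\label{ends}\\
|H_t(x)-H_s(x)-j(r)(t-s)|&\le Cw(1+t-s)^{2/3}.\label{inside}
\end{align}
\end{lemma}

\begin{proof}
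The first claim is a Poisson tail bound. The total jump rate is at most $Cn$. By stationarity, a set $B\subseteq\Omega_n$ is therefore visited before time $n^3$ with probability at most $Cn^4\nu_r(B)$. Hoeffding's inequality now gives \eqref{space}. Applied separately to even and odd bonds, it also shows that w.o.p., at all times, the sum of
\[
\xi_x(1-\xi_{x+1})-q\xi_{x+1}(1-\xi_x)-j(r)
\]
over any $\ell$ consecutive bonds is $O(w\sqrt\ell)$.

By Freedman's inequality and a union bound, w.o.p.\ the compensated current of every bond between any two integer times $s<t$ is $O(w\sqrt{t-s})$. The same holds for the reversed process. By \eqref{fb}, $(\kappa+\kappa^*)\bar J=\kappa^*N-\kappa N^*$. This proves \eqref{ends} for $x=0$ and integer times. The first claim extends it to all times, and symmetry gives $x=n$.

If $t-s\ge n$, then \eqref{inside} follows from \eqref{space} and \eqref{ends}. Otherwise let $\ell:=\lceil(1+t-s)^{2/3}\rceil$. The current through $x$ differs by at most $2\ell$ from the average current through $\ell$ consecutive bonds next to $x$. By the previous estimates, this average equals $j(r)(t-s)$ up to an error $Cw(t-s)/\sqrt\ell+Cw\sqrt{1+t-s}$.
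\end{proof}

\subsection{The minimum of two height functions}
Let $\xi\le\xi'$ be two open exclusion processes ordered as in (P1), with heights $H,H'$ to which integer constants may have been added. A site $x$ with $\xi_x<\xi'_x$ is a \emph{discrepancy}. The function $\Delta:=H-H'$ increases by one at each discrepancy and is otherwise constant. We give the discrepancy at $x$ the \emph{label} $\Delta(x)$. An \emph{activation} of $k$ is a ring at a bond whose two sites are the discrepancies with labels $k$ and $k+1$.

Activations change neither $\xi$ nor $\xi'$. Whether a ring is an activation is known before its type, right or left, is drawn. We may therefore draw the types of the activations from a separate i.i.d.\ sequence. Consequently:
\begin{itemize}
\item[(P5)] The types of the activations are i.i.d., and independent of the path of $(H,H')$ and of the times and labels of the activations.
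\end{itemize}

A \emph{path} is a function $\Phi:\Z\to\Z$ with increments in $\{0,1\}$ such that $\Phi(k)=k_+:=\max\{k,0\}$ for large $|k|$. Then $\Phi(k)\ge k_+$ for all $k$, and we define the area $|\Phi|:=\sum_k(\Phi(k)-k_+)$. An activation of $k$ acts on a path as follows. A right ring gives $\Phi(k)$ the smallest value compatible with $\Phi(k\pm1)$, and a left ring gives it the largest one. This update is monotone. With a random type, it preserves the \emph{blocking measure}, which gives $\Phi$ a weight proportional to $q^{|\Phi|}$, with $0^0=1$. Paths are in bijection with integer partitions, so $\sum_\Phi z^{|\Phi|}<\infty$ for every $z\in[0,1)$. Hence the area has exponential tails under the blocking measure.

\begin{lemma}\label{softmin}
There is a function $G$ which obeys the bulk rule and satisfies $G\le\min\{H,H'\}$ and $\xi_x\le G(x-1)-G(x)\le\xi'_x$. Its value at an end changes only when $H$ or $H'$ changes there. W.o.p., for all $t\le n^3$ and all $x$,
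\[
G_t(x)=\min\{H_t(x),H'_t(x)\}\quad\text{whenever}\quad|H_t(x)-H'_t(x)|\ge w.
\]
\end{lemma}

We denote this function by $H\curlywedge H'$. By a union bound, the lemma holds simultaneously for all additive constants of absolute value at most $n^4$. We may thus choose such constants after seeing the whole evolution.

\begin{proof}
Let $\Phi_0(k):=k_+$, let $\Phi_t$ evolve by the activations, and put
\begin{equation}\label{G}
G_t:=H_t-\Phi_t(\Delta_t).
\end{equation}
The two inequalities and the claim about the ends follow from the definition of a path and of an activation.

Consider a ring at the bond $x$. If it is an activation of $k$, then $G(x+i)=H(x)-\Phi(k+i)$ for $i=-1,0,1$, and the update of $\Phi$ is exactly \eqref{bulk}. Otherwise $\Delta(x+1)-\Delta(x-1)\le1$, so $\Phi$ is affine with slope $0$ or $1$ between these two values. On $\{x-1,x,x+1\}$, both before and after the ring, $G$ then differs by the same constant from $H$ or from $H'$. Hence $G$ obeys the bulk rule.

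Condition on the data in (P5). After each activation, $\Phi_t$ is stochastically dominated by the blocking measure, because it starts from the lowest path. If $\Phi(k)\ne k_+$ for some $|k|\ge w$, then $|\Phi|\ge w$. The expected number of activations up to time $n^3$ is $O(n^4)$. So the last claim fails with probability at most $Cn^4e^{-cw}$.
\end{proof}

\subsection{Loss of memory at low density}
Let $\xi^\sigma$ be the $\ASEP(\rho_-,\rho_-)$ started from $\sigma$, and let $H^\sigma$ be its height. Denote the empty configuration by $\varnothing$, and put $K(\sigma):=\max_x|H_0^\sigma(x)-H^-_0(x)|\le n$.

\begin{lemma}\label{wash}
W.o.p., for every $\sigma$ and every $t$ with $\max\{T,K(\sigma)/c_0\}\le t\le n^3$, we have $\xi^\sigma_x(t)=\xi^\varnothing_x(t)$ at all sites $x\le c_0t$. In particular, w.o.p.\ all the processes $\xi^\sigma$ coincide at time $t_0$.
\end{lemma}

\begin{proof}
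Fix $\sigma$ and $t$, and let
\[
K:=K(\sigma),\qquad a:=H^\sigma_t(0)-H^\varnothing_t(0),\qquad G:=(H^\varnothing+a)\curlywedge(H^\circ-K).
\]
We claim that $G\le H^\sigma$ during $[0,t]$. At time zero, $G\le H^\circ-K\le H^--K\le H^\sigma$. At the left end, (P4) gives $G_s(0)\le H^\varnothing_s(0)+a\le H^\sigma_s(0)$ for $s\le t$. Bulk rings preserve the inequality. At the right end, $\xi^\sigma$ uses every exit ring, after which $H^\sigma(n)=H^\sigma(n-1)\ge G(n-1)\ge G(n)$. After a ring of the clock of rate $\delta$, both functions drop by one from $n-1$ to $n$. The claim follows.

By (P2), $H^\varnothing_t(x)+a\le H^\sigma_t(0)\le H^-_t(0)+K$. By \eqref{ends}, $H^\circ_t(0)-H^-_t(0)\ge4c_0t$. For $x\le c_0t$ we obtain
\[
(H^\circ_t(x)-K)-(H^\varnothing_t(x)+a)\ge4c_0t-x-2K\ge w.
\]
Therefore $H^\sigma_t(x)\ge G_t(x)=H_t^\varnothing(x)+a$. The opposite inequality holds because $\xi^\varnothing\le\xi^\sigma$.
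\end{proof}

By stationarity, the lemma applies from every integer starting time up to $n^3$. By symmetry, it has an analogue for $\ASEP(\rho_+,\rho_+)$ near the right end, with the full configuration in place of $\varnothing$.

\subsection{Proof of Theorem \ref{shock}}
We work on the events of the three preceding lemmas. From time $t_0$ on we have $\eta\ge\xi^\varnothing=\xi^-$, and by symmetry $\eta\le\xi^+$. Fix $t\in[t_1,n^3]$ and let
\[
A_s:=H^-_s+a^-_t,\qquad B_s:=H^+_s+a^+_t,\qquad t_0\le s\le t.
\]
The constants are those of the final time $t$. By (P4),
\begin{equation}\label{sides}
A_s(0)\le H_s(0)\quad\text{and}\quad B_s(n)\le H_s(n)\qquad\text{for }t_0\le s\le t.
\end{equation}
At time $t$ these are equalities, and the sitewise order gives $H_t\le\min\{A_t,B_t\}$. Thus $A_t-B_t$ is non-positive at $0$ and non-negative at $n$. Its increments belong to $\{0,1\}$, so it vanishes at some point $z=z_t$.

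Let $F$ be $H^\circ$ plus the constant for which $F_t(z)=A_t(z)-T$. For large $n$ we have $j(\frac12)-j(\rho_\pm)\ge7c_0$. Since $T=w^4$, estimate \eqref{inside} gives
\begin{equation}\label{below}
\begin{split}
\min\{A_s(z),B_s(z)\}-F_s(z)&\ge T+7c_0(t-s)-Cw(1+t-s)^{2/3}\\
&\ge\tfrac12T+4c_0(t-s).
\end{split}
\end{equation}
So both $A\curlywedge F$ and $F\curlywedge B$ equal $F$ within distance one of $z$, during all of $[t_0,t]$. Define $G$ as the first of these functions for $x\le z$ and as the second for $x\ge z$. Then $G$ obeys the bulk rule.

By \eqref{sides}, $G\le H$ at both ends. By \eqref{sides} and \eqref{below}, for every $x$,
\[
G_{t_0}(x)\le F_{t_0}(z)+n\le H_{t_0}(0)+n-4c_0(t-t_0)\le H_{t_0}(x).
\]
Hence (P3) gives $G_t\le H_t$.

For $x\le z-R$, estimate \eqref{space} gives $F_t(x)-A_t(x)\ge-T+c(z-x)\ge w$. Therefore $A_t(x)=G_t(x)\le H_t(x)\le A_t(x)$. In the same way $H_t(x)=B_t(x)$ for $x\ge z+R$.

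Finally, \eqref{space} now shows that $\sum_{x\le y}\eta_x(t)=\rho y+(1-2\rho)(y-z)_++O(w\sqrt n)$ for all $y$. This gives the formulas for $M$ and $m$.\qed

\section{The convergence of the density of particles}

\subsection{The QCLT for the number of particles}
Let $\bar M$ be the point of $[0,1]$ closest to $M_{t_1}$. In $x_t(\bar M)$, the driving Brownian motion is independent of $\bar M$.

\begin{theorem}\label{qclt}
Uniformly in the initial law and in $t\in[0,w]$,
\[
d_K\big(M_{t_1+tn^2},x_t(\bar M)\big)=\Ot(n^{-1/3}).
\]
\end{theorem}

\begin{proof}
We use Lemmas \ref{discrete} and \ref{regular}, which are proved below. Let
\begin{equation}\label{grid}
\tau:=\lfloor n^{4/3}\rfloor,\qquad h:=\tau/n^2,\qquad s_k:=t_1+k\tau,\qquad y_k:=M_{s_k},
\end{equation}
and let $K:=\lfloor t/h\rfloor$. Take a $1$-Lipschitz function $f$ with $f(0)=0$, and let $g_u$ be the function of Lemma \ref{regular}, continued by constants outside $[-1,2]$. These functions are uniformly bounded, so events of negligible probability can be ignored. Put $u_k:=(K-k)h$. By the two lemmas, the difference $\E f(M_{t_1+tn^2})-\E f(x_t(\bar M))$ equals, up to $\Ot(\sqrt h)$, the expectation of
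\begin{equation}\label{telescope}
\begin{split}
g_h(y_K)-g_{(K+1)h}(y_0)={}&\sum_{k<K}\big(g_{u_k}(y_k+Y_k)-g_{u_k+h}(y_k)\big)\\
&+\sum_{k<K}\big(g_{u_k}(y_{k+1})-g_{u_k}(y_k+Y_k)\big).
\end{split}
\end{equation}

For $y\in[-\frac12,\frac32]$ and $u\ge h$, Taylor's formula gives
\begin{align*}
\E g_u(y+Y_k)&=g_u(y)+h\mc Ag_u(y)+\Ot(h^{3/2})(1+u^{-1}),\\
g_{u+h}(y)&=g_u(y)+h\mc Ag_u(y)+O(h^2)(1+u^{-3/2}).
\end{align*}
Since $Y_k$ is independent of $y_k$, the first sum in \eqref{telescope} has expectation
\[
\Ot(h^{3/2})\sum_{k<K}(1+u_k^{-1})=\Ot(\sqrt h).
\]

Now consider the second sum. If $\ell_k\ne0$, then $y_k+Y_k$ and $y_{k+1}$ lie within $\Ot(\sqrt h)$ of the same endpoint of $[0,1]$, where $g_{u_k}'$ vanishes. So the $k$-th term is at most
\[
\Ot(1/n)+\Ot(\sqrt h)(1+u_k^{-1/2})|\ell_k|
\]
in absolute value. The first terms add up to $\Ot(K/n)=\Ot(n^{-1/3})$. By Lemma \ref{discrete}(c), the second terms add up to $\Ot(\sqrt h)$ over each dyadic range of $u_k$, and there are $O(\log n)$ such ranges. Since $\sqrt h\le n^{-1/3}$, the theorem follows.
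\end{proof}

\subsection{The boundary currents}
Let $W_t:=H^-_t(0)-H^+_t(n)$. Then
\begin{equation}\label{skor}
X_t=W_t+a^-_t-a^+_t.
\end{equation}
For an integer $i\ge T$, start a process from $\varnothing$ at time $i-T$, and let it use only the left boundary rings of $\xi^-$ and the bonds $x<n/3$. Let $U_i$ be its left current during $(i,i+1]$. Define $V_i$ symmetrically, from the full configuration, the right boundary rings of $\xi^+$ and the bonds $x>2n/3$. The sequences $(U_i)$ and $(V_i)$ are stationary and independent of each other. Both $U_i$ and $V_i$ depend only on the rings in $(i-T,i+1]$.

An omitted clock can affect site $1$ only through a chain of about $n/3$ successive rings within time $T+1$, which has negligible probability. Hence Lemma \ref{wash} shows that w.o.p.
\begin{equation}\label{local}
H^-_{i+1}(0)-H^-_i(0)=U_i,\qquad H^+_{i+1}(n)-H^+_i(n)=V_i\qquad\text{for all }T\le i<n^3.
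\end{equation}

\begin{lemma}\label{variance}
For $t\le n^3$,
\[
\Var H^-_t(0)=(1-2\rho_-)j(\rho_-)\,t+\Ot(1).
\]
Consider also two copies of $\ASEP(\rho_-,\rho_-)$ which initially differ only at site $1$, the other sites having law $\nu_{\rho_-}$. With probability at least $c$, their discrepancy is never removed at the left end.
\end{lemma}

For the totally asymmetric process, the asymptotic variance was computed in \cite{DEM}.

\begin{proof}
Write $r=\rho_-$, $\xi=\xi^-$ and $\chi=r(1-r)$, and let $\Gamma_x(s):=\Cov(\xi_x(0),\xi_1(s))$. Since $\nu_r$ is a product measure, $\Gamma_x(s)/\chi$ is the probability that a single discrepancy started at $x$ is at site $1$ at time $s$. By Lemma \ref{wash} with $K(\sigma)\le1$, it is negligible for $s\in[T,n^3]$. By the last claim of that lemma and the Markov property, it is at most $2^{-\lfloor s/t_0\rfloor}$ for all $s$. The quantity $\Gamma_n(s)$ is also negligible for $s\le T$, since the discrepancy jumps at a bounded rate.

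Let $L^*$ be the generator of the reversal of $\xi$. Up to an additive constant, $-L^*X=\kappa^*\xi_1+\kappa'\xi_n$ with $0\le\kappa'\le C$. Integrating the derivative of $s\mapsto\Cov(X(\xi(0)),\xi_1(s))$, we get
\begin{equation}\label{sumrule}
\chi=\kappa^*\int_0^\infty\Gamma_1(s)\,ds+\kappa'\int_0^\infty\Gamma_n(s)\,ds.
\end{equation}
Therefore
\[
\E I_t^2=2\int_0^t(t-s)\Gamma_1(s)\,ds=\frac{2\chi t}{\kappa^*}+O(T^2).
\]
By \eqref{fb}, $\kappa^*N_t^2+\kappa(N^*_t)^2=(\kappa+\kappa^*)(\bar J_t^2+\kappa\kappa^*I_t^2)$. Taking expectations,
\[
\E\bar J_t^2=\big(\alpha(1-r)+\gamma r-2\kappa\chi\big)t+O(T^2)=(1-2r)j(r)t+O(T^2).
\]

A discrepancy at site $1$ is removed at rate $\kappa$. By \eqref{sumrule}, the probability that this ever happens is $\kappa\chi^{-1}\int_0^\infty\Gamma_1\le\kappa/\kappa^*$. This is at most $1-c$ by \eqref{kappa}.
\end{proof}

\subsection{The discrete approximation}
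With the notation \eqref{grid}, let
\[
Y_k:=\frac1{(1-2\rho)n}\sum_{i=s_k+T}^{s_{k+1}-1}(U_i-V_i).
\]
This variable is independent of the history up to time $s_k$. Let $\ell_k$ be the increment of $(a^--a^+)/((1-2\rho)n)$ over $[s_k,s_{k+1}]$.

\begin{lemma}\label{discrete}
We have
\[
\E Y_k=vh+\Ot(h^{3/2}),\qquad \E Y_k^2=2Dh+\Ot(h^{3/2}),\qquad \E|Y_k|^3=\Ot(h^{3/2}).
\]
W.o.p.\ the following holds for the indices $k\le w/h$.
\begin{itemize}
\item[(a)] We have $y_{k+1}=y_k+Y_k+\ell_k+\Ot(1/n)$. Both $|Y_k|$ and the oscillation of $M$ on $[s_k,s_{k+1}]$ are $\Ot(\sqrt h)$.
\item[(b)] The point $y_k$ is within $\Ot(\sqrt h)$ of $[0,1]$. If $\ell_k\ne0$, it is within $\Ot(\sqrt h)$ of $\{0,1\}$.
\item[(c)] The sum of $|\ell_k|$ over any $p$ consecutive indices is $\Ot(\sqrt{ph})$.
\end{itemize}
\end{lemma}

\begin{proof}
Observe that $j(\rho_-)-j(\rho_+)=(1-2\rho)v/n$ and that $h^{3/2}\sim1/n$. All the variables in \eqref{local} are dominated by Poisson variables, so \eqref{local} can be used in moment computations with a negligible error. The mean of $Y_k$ then follows from stationarity. By Lemma \ref{variance}, its symmetric version and the independence of $(U_i)$ and $(V_i)$,
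\[
\Var Y_k=\frac{2(1-2\rho)j(\rho)\tau+O(\tau/n)+\Ot(1)}{(1-2\rho)^2n^2}=2Dh+\Ot(h^{3/2}).
\]
The bounds on $|Y_k|$ and $\E|Y_k|^3$ follow from \eqref{ends}. The identity in (a) follows from \eqref{skor} and \eqref{local}.

By Theorem \ref{shock}, $M$ stays within $\varepsilon:=Cw/\sqrt n$ of $[0,1]$. By (P4), $a^-$ can decrease only when $\eta_1\ne\xi^-_1$. This forces $z_t\le R$, hence $M\ge1-\varepsilon$. Likewise $a^+$ can decrease only when $M\le\varepsilon$.

Consider a time interval of length $un^2$ with $h\le u\le w^{-3}$. By \eqref{ends}, the oscillation of $W/n$ on it is $O(w\sqrt u)$. Let $s<t$ belong to the interval. Apply \eqref{skor} from the last jump of $a^+$ in $(s,t]$, or from $s$ if there is none. This gives $M_t-M_s\le Cw\sqrt u+C\varepsilon$. Using $a^-$ gives the same bound for $M_s-M_t$. So the oscillation of $M$ is $O(w\sqrt u)=o(1)$.

It follows that at most one of $a^-$, $a^+$ varies on the interval. By \eqref{skor}, its total variation there is $O(nw\sqrt u)$. This completes (a) and (b), and proves (c) for $ph\le w^{-3}$. Longer ranges split into $\Ot(1)$ ranges of this kind.
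\end{proof}

\subsection{Regularity of the Fokker--Planck equation}

\begin{lemma}\label{regular}
Let $f$ be $1$-Lipschitz. The function $g_u(x):=\E f(x_u(x))$ extends to a smooth solution of $\partial_ug=\mc Ag$ on $(0,\infty)\times\R$, with $g_u'(0)=g_u'(1)=0$ and
\[
\sup_{[-1,2]}|\partial_x^kg_u|\le C\big(1+u^{-(k-1)/2}\big),\qquad1\le k\le4.
\]
On $[0,1]$ we have $|g_{u+s}-g_u|\le C\sqrt s$ for $u\ge0$ and $0\le s\le1$.
\end{lemma}

\begin{proof}
The function $g$ solves the Neumann problem. Since $\partial_x$ commutes with $\mc A$, its derivative solves the Dirichlet problem. Hence $e^{\vartheta x+D\vartheta^2u}g'_u(x)$ solves $\partial_u\psi=D\psi''$ with Dirichlet conditions. It is therefore the convolution of the Gaussian density of variance $2Du$ with the odd $2$-periodic extension of the bounded function $e^{\vartheta x}f'(x)$.

This formula extends $g'$, and hence $g$, to $\R$. Differentiating the Gaussian density gives the bounds. The function $(\partial_u-\mc A)g$ is constant in $x$ and vanishes on $[0,1]$, so it vanishes everywhere. For the last claim, integrate $|\partial_ug|\le C(1+u^{-1/2})$.
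\end{proof}

\subsection{The starting point of the diffusion}

\begin{lemma}\label{start}
If $\eta(0)=\sigma$, then $M_{t_1}-m(\sigma)\to0$ in probability, uniformly in $\sigma$.
\end{lemma}

\begin{proof}
Let $E:=\min_y\{H_0(y)+(1-\rho)y\}$. We will show that, in probability and uniformly in $\sigma$,
\begin{equation}\label{lax}
H_{t_1}(0)=E+j(\rho)t_1+o(n).
\end{equation}
The symmetric statement is $H_{t_1}(n)=\min_y\{H_0(y)-\rho(n-y)\}+j(\rho)t_1+o(n)$. Subtracting it from \eqref{lax} gives the lemma.

For the lower bound, let $G:=(H^--\lceil n^{2/3}\rceil)\curlywedge H^+$. By Lemmas \ref{apriori} and \ref{softmin}, w.o.p.\ $G$ equals its first argument at $x=0,1$ and its second argument at $x=n-1,n$, up to time $t_1$. So it evolves as a height function of $\ASEP(\rho_-,\rho_+)$. By \eqref{space},
\[
H_0\ge E+H^+_0-\Ot(\sqrt n)\ge E+G_0-\Ot(\sqrt n).
\]
Now (P2) and \eqref{ends} give $H_{t_1}(0)\ge E+j(\rho)t_1-o(n)$.

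For the upper bound, fix a small $\varepsilon>0$ and let $v_*:=(1-q)(1-2\rho)$. Suppose that $u\le\varepsilon n/10$ and that $x$ and $x-v_*u$ belong to $[\varepsilon n,(1-\varepsilon)n]$; we omit integer parts. We claim that for any given time $s$,
\begin{equation}\label{char}
H_{s+u}(x-v_*u)\le H_s(x)+j(\rho)u+(1-\rho)v_*u+o(n).
\end{equation}
To see this, extend $\eta(s)$ to $\Z$ and run the ASEP on $\Z$ with the same bulk clocks. W.o.p.\ this does not affect the left-hand side, because no chain of rings travels the distance $\varepsilon n$ in time $u$. The initial height is at most $H_s(x)+(x-\cdot)_+$. So \eqref{char} follows from the monotonicity of \eqref{bulk} and Proposition \ref{fan}, since $j(r)+v_*r$ is maximal at $r=1-\rho$.

Start from the point of $[\varepsilon n,(1-\varepsilon)n]$ closest to a minimizer in the definition of $E$. Apply \eqref{char} $O(1/\varepsilon)$ times, until the point $\varepsilon n$ is reached. We obtain a deterministic integer time $s_*\le n/v_*\le t_1$ such that
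\[
H_{s_*}(0)\le E+j(\rho)s_*+C\varepsilon n+o(n).
\]
By (P2), $H_{t_1}(0)-H_{s_*}(0)$ is at most the left current of the $\ASEP(\rho_-,\rho_-)$ started from $\varnothing$ at time $s_*$. By Lemma \ref{wash}, this current differs from that of $\xi^-$ by $\Ot(1)$. By \eqref{ends} it equals $j(\rho)(t_1-s_*)+o(n)$. Letting $\varepsilon\to0$ proves \eqref{lax}.
\end{proof}

\section{Thermalization and convergence in total variation}

We first define the states to which the process thermalizes. Given an ordered pair of configurations $\omega=(\xi^-,\xi^+)$ and an integer $k$, let
\begin{equation}\label{labels}
\Delta(x):=k-X(\xi^+)+\sum_{y\le x}(\xi^+_y-\xi^-_y),
\end{equation}
and give the discrepancy at $x$ the label $\Delta(x)$. Let $\mc R$ be the set of paths with $\Phi(i)=i_+$ for $|i|\ge R$. Sample $\Phi$ from the blocking measure conditioned on $\mc R$. Add to $\xi^-$ a particle at the discrepancy labelled $i$ whenever $\Phi(i)-\Phi(i-1)=1$. We denote the law of the resulting configuration by $\mathsf K(\omega,k;\cdot)$.

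For an integer $\theta\in[n^{3/2},2n^{3/2}]$, let $\hat W:=\sum_{i=T}^{\theta-1}(U_i-V_i)$. Start $\ASEP(\rho_-,\rho_-)$ empty and $\ASEP(\rho_+,\rho_+)$ full at time $\theta-t_0$, and let $\hat\omega$ be the resulting pair at time $\theta$. Define
\[
\mc Q^\theta_k:=\Law(\hat\omega,k+\hat W),\qquad \theta_n:=\lfloor2n^{3/2}\rfloor,\qquad \mc S_k:=\mc Q_k^{\theta_n}\mathsf K.
\]

\begin{theorem}[Thermalization]\label{therm}
Uniformly in the initial law and in the integer $s\in[t_1,n^3/2]$,
\[
\big\|\Law(\eta(s+\theta_n))-\E\,\mc S_{X_s}\big\|\le\P\big(M_s\notin[n^{-1/5},1-n^{-1/5}]\big)+o(1).
\]
Moreover, $\|\mc S_k-\mc S_{k+1}\|=\Ot(n^{-3/4})$ uniformly in $k$.
\end{theorem}

Fix $s$ as in the theorem, and let $\omega_t:=(\xi^-(t),\xi^+(t))$ and $k_t:=X_s+W_t-W_s$.

\subsection{Smoothness of the current}

\begin{lemma}\label{smooth}
Uniformly in $k$ and in the integer $\theta\in[n^{3/2},2n^{3/2}]$,
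\[
\|\mc Q^\theta_k-\mc Q^\theta_{k+1}\|=\Ot(n^{-3/4}),\qquad\big\|\Law(\omega_{s+\theta},k_{s+\theta})-\E\,\mc Q^\theta_{X_s}\big\|=\Ot(n^{-3/4}).
\]
\end{lemma}

\begin{proof}
Move the origin of time to $s$. For $1\le i\le\theta/(6T)$, let $\Pi_i$ be the set of entrance rings used by $\xi^-$ during $(3iT,3iT+1]$. Let $\mc H$ be the $\sigma$-algebra generated by all the remaining randomness, including the past. Put
\[
Z_i:=\sum_{l=3iT}^{3iT+T}U_l,\qquad\varepsilon_i:=1-\|\Law(Z_i\mid\mc H)-\Law(Z_i+1\mid\mc H)\|.
\]
The variables $Z_i$ depend on disjoint time intervals. Hence they are independent given $\mc H$, and the $\varepsilon_i$ are i.i.d. The variables $X_0$, $W_T-W_0$, $\hat\omega$ and $\hat W-\sum_iZ_i$ are $\mc H$-measurable.

We claim that $\E\varepsilon_i\ge c$. Add to $\Pi_i$ one ring at an independent uniform time, and let $Z_i'$ be the new value of $Z_i$. Let $\alpha=\alpha(\rho_-)$, and let $p\ge\alpha$ be a fixed integer. On the event $\{|\Pi_i|<p\}$, the law of the enlarged set is at most $p/\alpha$ times the law of $\Pi_i$. Since $\varepsilon_i=\sum_z\min\{\P(Z_i=z\mid\mc H),\P(Z_i=z+1\mid\mc H)\}$, it follows that
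\[
\varepsilon_i\ge\frac\alpha p\,\P\big(Z_i'=Z_i+1,\ |\Pi_i|<p\mid\mc H\big).
\]
The same domination shows that, on $\{|\Pi_i|<p\}$, identity \eqref{local} also holds w.o.p.\ with the additional ring.

At the time of this ring, $\xi^-$ has law $\nu_{\rho_-}$. With probability $1-\rho_-$ the ring adds a particle. By Lemma \ref{variance}, with conditional probability at least $c$ the resulting discrepancy is never removed at the left end. In that case the left current remains larger by exactly one. Taking $p$ large proves the claim.

By Hoeffding's inequality, $\sum_i\varepsilon_i\ge c\theta/T$ w.o.p. Proposition \ref{mineka} then gives
\begin{equation}\label{condsmooth}
\E\|\Law(\hat W\mid\mc H)-\Law(\hat W+1\mid\mc H)\|=\Ot(n^{-3/4}).
\end{equation}
This proves the first estimate.

By Lemma \ref{wash} and \eqref{local}, w.o.p.
\[
(\omega_\theta,k_\theta)=\big(\hat\omega,X_0+(W_T-W_0)+\hat W\big)\quad\text{and}\quad W_T-W_0=\Ot(1).
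\]
By \eqref{condsmooth}, deleting the term $W_T-W_0$ changes the law by $\Ot(n^{-3/4})$. Since $(\hat\omega,\hat W)$ is independent of $X_0$, the second estimate follows.
\end{proof}

\subsection{The discrepancies near the shock}
For $t\ge s$ we label the discrepancies of $\omega_t$ by \eqref{labels} with $k=k_t$. Then $\Delta_t-(H^-_t-H^+_t)$ is constant in space and time. So the notion of activation and property (P5) apply from time $s$ on. A \emph{sweep} is a time interval in which every $i$ with $|i|<R$ is activated.

Let $g:=\lceil(\log\log n)^2\rceil$. We call $(\omega,k)$ \emph{tight} if any two consecutive discrepancies with labels in $[-R,R]$ are at distance at most $g$.

\begin{lemma}\label{tight}
Uniformly in the integer $t\in[s+\theta_n-n,s+\theta_n]$, the pair $(\omega_t,k_t)$ is tight with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $p:=\lfloor\sqrt n\rfloor$. By Lemma \ref{smooth}, replacing $k_t$ by $k_t+l$ with $0\le l<p$ changes the probability by $\Ot(n^{-1/4})$. It therefore suffices to show that, w.o.p., the fraction of such $l$ for which $(\omega_t,k_t+l)$ is not tight is $o(1)$.

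Only $p+2R$ consecutive labels are involved. By \eqref{space}, the corresponding discrepancies lie in an interval of length $Cp$. A gap longer than $g$ begins with a block of $g$ sites on which $\xi^-=\xi^+$. On this block, either $\xi^-$ has at least $g/2$ particles or $\xi^+$ has at most $g/2$. Each of these events has probability at most $e^{-cg}$ under the corresponding product measure.

Apply Hoeffding's inequality to $\xi^-$ and to $\xi^+$ separately, grouping the blocks by their position modulo $g$. Since $e^{-cg}=n^{-o(1)}$, w.o.p.\ every interval of length $Cp$ contains $O(pe^{-cg})$ such blocks. Each long gap affects at most $2R$ values of $l$. So the fraction is $O(Re^{-cg})=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{therm}}
The second claim follows from Lemma \ref{smooth}. For the first, let $\mc E$ be the event that $M_s\in[n^{-1/5},1-n^{-1/5}]$ and that the conclusions of Theorem \ref{shock} and Lemma \ref{apriori} hold. Write $s':=s+\theta_n$.

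On $\mc E$, the oscillation of $W$ on $[s,s']$ is $\Ot(n^{3/4})=o(n^{4/5})$. As in the proof of Lemma \ref{discrete}, $a^-$ and $a^+$ can jump only when $M$ is within $Cw/\sqrt n$ of $\{0,1\}$. By \eqref{skor} they are therefore constant on $[s,s']$. During this interval we thus have $X_t=k_t$ and
\[
\Delta_t=(H^-_t+a^-_s)-(H^+_t+a^+_s).
\]
The point $z_t$ stays at distance at least $n^{4/5}/2$ from the ends. By \eqref{space}, all the labels in $[-R,R]$ are present, away from the ends.

Since $\xi^-\le\eta\le\xi^+$, we can write $H_t=H^-_t+a^-_s-\Phi_t(\Delta_t)$. We have $\Delta_t(z_t)=0$, and $\Delta_t$ is $1$-Lipschitz. So Theorem \ref{shock} shows that we may take $\Phi_t\in\mc R$. By the computation following \eqref{G}, $\Phi_t$ evolves by the activations of the labels $|i|<R$.

Next we count the sweeps in $[s'-n,s']$. By Lemma \ref{tight} and Markov's inequality, with probability $1-o(1)$ the pair $(\omega_t,k_t)$ is tight for at least $n/2$ integers $t\in[s'-n,s')$. At such a time, let $|i|<R$, and suppose that the discrepancies $i$ and $i+1$ are present. They span an interval of at most $g+1$ sites.

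A suitable sequence of at most $g^2$ right rings sorts $\xi^-+\xi^+$ on this interval in increasing order. The two discrepancies are then adjacent, and one more ring activates $i$. Given the past, the probability that these are exactly the rings touching the interval during $(t,t+1]$ is at least $e^{-Cg^3}=n^{-o(1)}$. We try in this way to activate the labels $|i|<R$ in cyclic order. Only $2R^4$ successes are needed for $R^3$ disjoint sweeps. Hence the probability that $\mc E$ holds and that there are fewer than $R^3$ disjoint sweeps is $o(1)$.

At time $s'-n$, sample an independent path $\tilde\Phi$ from the blocking measure conditioned on $\mc R$. Let it evolve by the same activations of the labels $|i|<R$. By (P5), $\tilde\Phi_{s'}$ has the same law and is independent of $(\omega_{s'},k_{s'})$. So the configuration $\tilde\eta$ built from $(\omega_{s'},k_{s'},\tilde\Phi_{s'})$ has law $\Law(\omega_{s'},k_{s'})\mathsf K$.

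By (P5) and Lemma \ref{sweeps}, the probability that there are $R^3$ disjoint sweeps and that two paths of $\mc R$ have not merged is $o(1)$. Therefore
\[
\P(\eta(s')\ne\tilde\eta)\le\P(\mc E^c)+o(1).
\]
Lemma \ref{smooth} concludes the proof.\qed

\subsection{Proof of Theorem \ref{main}}
In a time at most $1$, the value of $m$ changes w.o.p.\ by $O(w/n)$. By the Markov property and the continuity of $p$, we may thus replace the time $tn^2$ by its integer part.

Let $s:=\lfloor tn^2\rfloor-\theta_n$, so that $t':=(s-t_1)/n^2\to t$. Let $k(x):=\lfloor\rho n+(1-2\rho)nx\rfloor$. By Theorem \ref{qclt} there is a coupling such that
\[
\E\big|X_s-k(x_{t'}(\bar M))\big|=\Ot(n^{2/3}).
\]
Since $x_{t'}(\bar M)$ has a bounded density, the probability in Theorem \ref{therm} tends to zero. The two claims of that theorem give
\[
\big\|\Law(\eta(s+\theta_n))-\E\,\mc S_{k(x_{t'}(\bar M))}\big\|\le o(1)+\Ot(n^{2/3-3/4})=o(1).
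\]
By Lemma \ref{start} and the uniform continuity of $p$, we conclude that
\begin{equation}\label{mixture}
\max_\sigma\Big\|P^n_{tn^2}(\sigma,\cdot)-\int p_t(m(\sigma),x)\,\mc S_{k(x)}\,\varpi(dx)\Big\|\to0.
\end{equation}

Now repeat the argument with initial law $\mu^n$ and $s=t_1+wn^2$. By \eqref{kernel}, $p_w\to1$ uniformly. Hence
\begin{equation}\label{stat}
\Big\|\mu^n-\int\mc S_{k(x)}\,\varpi(dx)\Big\|\to0.
\end{equation}

Fix $x\in(0,1)$. W.o.p., $\hat W=o(n)$ and the two components of $\hat\omega$ satisfy \eqref{space}. In the construction of $\mc S_{k(x)}$, the discrepancies with labels in $[-R,R]$ are then located at $(1-x)n+o(n)$. Hence $m\to x$ in probability under $\mc S_{k(x)}$.

With \eqref{stat}, this proves that the law of $m$ under $\mu^n$ converges to $\varpi$. It also allows us to replace $p_t(m(\sigma),x)\mc S_{k(x)}(\eta)$ in \eqref{mixture} by $p_t(m(\sigma),m(\eta))\mc S_{k(x)}(\eta)$, uniformly in $\sigma$. Since $p_t$ is bounded, \eqref{stat} finishes the proof.\qed

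\subsection{Proof of Theorem \ref{profile}}
The functions $|p_t(y,\cdot)-1|$, $y\in[0,1]$, are equicontinuous. So the first claim follows from Theorem \ref{main}. The function $m$ takes the values $0$ and $1$, and it changes by $O(1/n)$ when one site is changed. Its range thus becomes dense in $[0,1]$, and the worst-case distance converges to $\mc G(t)$.

The function $\mc G$ is continuous on $(0,\infty)$, with limits $1$ and $0$ at the two ends. It is positive because $p_t\not\equiv1$. It is strictly decreasing because $\mc G(t+u)\le(1-\min p_u)\mc G(t)$. The limit of the mixing time follows.

If $b=0$, the diffusion is the image under $x\mapsto|x|$ of a Brownian motion on the circle $\R/2\Z$. On the circle, the distance to equilibrium does not depend on the starting point. The map does not increase this distance, and it preserves it when the starting point is $0$. So $\mc G(t)=\mc G(t;0)$, and \eqref{kernel} gives the formula.\qed

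\subsection{Proof of Theorem \ref{spectrum}}
We use the operator norm on $\ell^\infty(\Omega_n)$. Let $P:=P^n_{n^2}$ and $\Sigma:=\{0\}\cup\{e^{-\lambda_k};k\ge0\}$, and fix an integer $K$.

By Theorem \ref{main}, the Gram matrix of $\phi_0\circ m,\dots,\phi_K\circ m$ in $L^2(\mu^n)$ tends to the identity. So the Gram--Schmidt procedure changes these functions by $o(1)$ in the uniform norm. Let $E_0,\dots,E_K$ be the orthogonal projections onto the resulting functions, and let $B:=\sum_{k\le K}e^{-\lambda_k}E_k$. For $n$ large we have $\|E_k\|\le C$, with $C$ independent of $K$. Theorem \ref{main} and \eqref{kernel} give
\[
\limsup_{n\to\infty}\|P-B\|\le C\sum_{k>K}e^{-\lambda_k}.
\]
If $z\in\mathbb C$ is at distance at least $\varepsilon$ from $\Sigma$, then
\[
(z-B)^{-1}=\frac1z+\sum_{k\le K}\frac{e^{-\lambda_k}}{z(z-e^{-\lambda_k})}E_k
\]
has norm at most $\varepsilon^{-1}+C\varepsilon^{-2}$. Take $K$ large and then $n$ large. The Neumann series shows that no such $z$ is an eigenvalue of $B+u(P-B)$, for any $u\in[0,1]$.

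Now fix $k_0$, let $2\varepsilon<\min_{k\le k_0}(e^{-\lambda_k}-e^{-\lambda_{k+1}})$, and take $K>k_0$. Eigenvalues depend continuously on $u$. Hence, for each $k\le k_0$, the matrix $P$ has exactly one eigenvalue within $\varepsilon$ of $e^{-\lambda_k}$, counted with algebraic multiplicity. All its other eigenvalues have smaller modulus than these.

The eigenvalues of $P$ are the numbers $\exp(-n^2\lambda^n_k)$. The spectrum of $L_n$ is invariant under complex conjugation, so a non-real $\lambda^n_k$ would put two eigenvalues of $P$ in the same disc. Thus, for $k\le k_0$, the eigenvalue $\lambda^n_k$ is real and simple, and $|\exp(-n^2\lambda_k^n)-e^{-\lambda_k}|<\varepsilon$. Let $\varepsilon\to0$.\qed

\appendix
\section{}

The first lemma uses the exponential weights of \cite{GPR,LL}.

\begin{lemma}\label{sweeps}
Fix a finite sequence of labels $|i|<R$ which contains $R^3$ disjoint sweeps. Apply the corresponding activations, with i.i.d.\ types, to all the paths of $\mc R$ simultaneously. All the paths merge with probability $1-o(1)$, uniformly in the sequence.
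\end{lemma}

\begin{proof}
If $q=0$, each sweep decreases the area of every path other than the lowest one. Areas are at most $R^2$, so all the paths merge.

Let $q>0$ and $\psi_i(\Phi):=q^{i/2-\Phi(i)}$. Whether or not $\Phi(i)$ can take two values, the mean of $\psi_i$ after an activation of $i$ is
\[
\frac\zeta2(\psi_{i-1}+\psi_{i+1}),\qquad\zeta:=\frac{2\sqrt q}{1+q}<1.
\]
By monotonicity it suffices to follow the highest and the lowest path. Let $e_i\ge0$ be the mean difference between their values of $\psi_i$. Then $e_{\pm R}=0$, and initially $e_i\le q^{-R}$. An activation does not increase $\max_ie_i$, and a sweep multiplies it by at most $\zeta$. If the two paths differ at $i$, their values of $\psi_i$ differ by at least $q^{-1}-1$. So they fail to merge with probability at most $CRq^{-R}\zeta^{R^3}$.
\end{proof}

We also used the following two published results.

\begin{proposition}[{\cite[Corollary 1.6]{MR}}]\label{mineka}
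Let $Z_1,\dots,Z_p$ be independent integer-valued random variables with sum $S$, and let $\varepsilon_i:=1-\|\Law(Z_i)-\Law(Z_i+1)\|$. Then
\[
\|\Law(S)-\Law(S+1)\|\le\Big(\sum_i\varepsilon_i\Big)^{-1/2}.
\]
\end{proposition}

\begin{proposition}[\cite{Ros,BF,AV}]\label{fan}
Start the ASEP on $\Z$, with rates $1$ and $q$, with particles exactly at the sites $x\le0$. Let $H_u(x)$ be the number of particles to the right of $x$ at time $u$. For every $y\in\R$,
\[
\frac{H_u(\lfloor yu\rfloor)}u\longrightarrow\max_{r\in[0,1]}\{(1-q)r(1-r)-yr\}
\]
in probability as $u\to\infty$.
\end{proposition}

\end{document}
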